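\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\def\QED{\hfill {\bf Q.E.D.}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}

\title{\bf Polynomial evaluation at fixed points using circuits of unrestricted depth: a superlinear lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evaluating a polynomial of degree less than $n$ at $n$ points takes $\Omega(n\log n)$ operations when the points are part of the input. When they are fixed in advance, superlinear bounds have been known only for circuits of restricted depth (Shoup and Smolensky, 1991) or with bounded constants.
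In this paper, we remove both restrictions. We prove that for algebraically independent points, and for suitable roots of unity, every arithmetic circuit for evaluation or interpolation has $\Omega(n\log n/\log\log n)$ gates.
The same bound holds with high probability for points drawn from any set of at least $2^{\log^2 n}$ elements of any field. It applies to every encoder, and to every sparse parity-check description, of a constant-rate Reed--Solomon code on these points.
We also show that $\Omega(n\log n)$ entries of the Vandermonde matrix must be changed to reduce its rank to $n/100$.
The difficulty is that the problem has only $n$ parameters, while a deep circuit depends on its constants through polynomials of very high degree.
Our approach resembles a scheme from interference alignment, in which an elimination argument handles the equations and an induction exploits the rank inequalities.
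\end{abstract}

\section{Introduction}

Multipoint evaluation and interpolation are basic operations of computer algebra, coding theory and cryptography. In many applications the points, which we call \emph{nodes}, are chosen only once. A Reed--Solomon encoder, for instance, uses the same nodes for every message and may precompute with them for free. The task is then to multiply a fixed Vandermonde matrix by a variable vector. The known superlinear lower bounds for this task limit either the depth of the circuit or the magnitude of its constants. We drop both limits and ask: can evaluation at every choice of $n$ fixed nodes be done with $O(n)$ arithmetic operations?

\subsection{Prior Work}

Over $\C$, evaluation and interpolation can be done with $O(n\log^2 n)$ operations \cite{BM}. Strassen \cite{Str73} proved that $\Omega(n\log n)$ multiplications and divisions are needed if the nodes are inputs. His argument charges for computing with the nodes, and it gives nothing once they are constants. For fixed nodes, Morgenstern's determinant bound \cite{Mor} gives superlinear bounds for linear circuits whose constants are bounded in absolute value.

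The closest earlier result is due to Shoup and Smolensky \cite{SS}. They allowed arbitrary constants and showed that, for suitable nodes such as algebraically independent ones, a circuit of depth $d$ has size $\Omega(n\log n/\log d)$. They also obtained stronger bounds for constant depth. Their bound becomes linear as soon as $d=n^{\Omega(1)}$, so it leaves the case of general circuits open. Their method, which measures the dimension spanned by products of matrix entries, was later applied to rigidity and to matrix factorization \cite{LokSurvey,KV}. We know of no earlier superlinear bound for a Vandermonde matrix when both the depth and the constants are unrestricted.

A second line of work uses structural properties of the matrix. Nonvanishing of all minors is not enough, since some matrices with this property have circuits of linear size \cite{Val}. Valiant \cite{Val} proposed matrix rigidity instead, which would give lower bounds for logarithmic depth. Lokam \cite{Lok} proved that $\Omega(n^2)$ entries of a generic Vandermonde matrix must be changed to reduce its rank to $\epsilon\sqrt n$. For target rank $r$ proportional to $n$, his bound is void, and the general bound $\Omega(\frac{n^2}{r}\log\frac nr)$ of \cite{SSS} is linear. In the other direction, Fourier matrices are not rigid in Valiant's sense \cite{DL}. Neither is any Vandermonde matrix over a field of fixed characteristic and quasipolynomial size \cite{BGKM}.

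A scheme similar to ours appears in a different area. Sun and Luo \cite{SL}, building on \cite{RLL}, bounded the number of users that can communicate by interference alignment. Their problem is a hybrid system of zero-forcing equations and rank inequalities, with generic but structured coefficients. They fix the combinatorial type of a solution and lift the system to a larger space. They then eliminate the design variables to obtain a polynomial relation among the generic parameters, and bring in the inequalities by an induction over smaller systems. Circuits are not considered in \cite{SL}.

\subsection{Contributions of This Work}

\subsubsection{Overview of Contributions}

We answer the question above in the negative. To treat evaluation, interpolation and encoding together, we bound a single quantity, the \emph{description size} of a Reed--Solomon code. This is the least number of nonzero coefficients in a linear system that defines the code, with auxiliary unknowns allowed. Every circuit for one of these tasks yields such a system, whatever its depth.

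The link with alignment comes from letting nodes coincide. Suppose that one circuit layout works for generic nodes. Then its algebraic identities remain valid when a group of $m$ nodes is made equal to another group of $m$ nodes, in any of the $m!$ possible orders. Each order makes the generator matrix a solution of a different $m$-user alignment system. We show that a small layout cannot be consistent with all of them.

\subsubsection{Detailed Summary of Contributions}

(i) For generic nodes, and for roots of unity of distinct and sufficiently large prime orders, we prove that evaluation and interpolation need $\Omega(n\log n/\log\log n)$ gates (Theorem \ref{thm:generic} and Corollary \ref{cor:circuits}). This is the bound that \cite{SS} gives for polylogarithmic depth, now with no assumption on the depth.

(ii) We prove a superlinear bound for random nodes from any set of size $n^{\omega(1)}$, in any field (Theorem \ref{thm:random}). Thus there are hard nodes that are integers of $O(\log^2 n)$ bits. There are also hard nodes in the finite fields over which \cite{BGKM} rules out the rigidity approach. As a further application, we obtain superlinear rigidity at linear target rank (Theorem \ref{thm:rigid}).

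(iii) On the technical side, our plan resembles that of \cite{SL}: fix a type, lift, eliminate, and use the inequalities inductively. Several ingredients are older. Eliminating the constants of a circuit by counting monomials goes back to Strassen \cite{Str74}, and doing so with products of entries is the method of \cite{SS}. Separating zero patterns by linearly independent products is the idea of \cite{RBG}. That minors of a transfer matrix are multilinear in the edge weights is classical \cite{Lin} and is used in network coding \cite{Ho}. The new step is to replace entries by large minors and to show that $\lceil\log m\rceil$ of them identify an $m$-user alignment. This is what makes the count independent of the depth.

\section{Computational Model}

Throughout, $\F$ is a field, $\F_0$ is its prime field, $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. For a matrix $G$, we write $G_S$ for the submatrix with rows in $S$, and $G[S,T]$ for the submatrix with rows in $S$ and columns in $T$. For distinct nodes $x=(x_1,\dots,x_n)\in\F^n$, let $V(x)=(x_i^{j-1})_{i,j\in[n]}$ and
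\[
\RS_k(x)=\{(f(x_1),\dots,f(x_n)) \mid f\in\F[X],\ \deg f<k\}.
\]
The first $k$ columns of $V(x)$ form a generator matrix of this code, that is, they are a basis of it.

\subsection{Description Size}\label{sec:desc}

Let $\cC\subseteq\F^n$ be a subspace of dimension $k$, and let $\K$ be any extension field of $\F$. A \emph{description} of $\cC$ over $\K$ is a matrix $H=[A\ B]$, with $A\in\K^{a\times n}$ and $B\in\K^{a\times b}$, such that
\begin{equation}\label{eq:desc}
\mathrm{span}_\K(\cC)=\{y\in\K^n \mid Ay+Bu=0 \text{ for some } u\in\K^b\}.
\end{equation}
We call the unknowns $y$ \emph{visible} and the unknowns $u$ \emph{hidden}. The \emph{size} of $H$ is its number of nonzero entries. The \emph{description size} $\sigma(\cC)$ is the least size of a description, over all $\K$. Multiplying the coordinates of $\cC$ by nonzero scalars does not change $\sigma(\cC)$.

A description is \emph{reduced} if it satisfies the rank conditions
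\begin{equation}\label{eq:rank}
\mathrm{rank}(H)=a,\qquad \mathrm{rank}(B)=b.
\end{equation}
Any description can be made reduced without increasing its size: keep a row basis of $H$, and then keep a column basis of $B$. For a reduced description, the projection from $\ker H$ onto $\mathrm{span}_\K(\cC)$ is bijective, so $a=n-k+b$. Every row is nonzero, so both $a$ and $b$ are at most the size. The \emph{pattern} $\cP$ of a reduced description consists of $b$ and the set of positions of its nonzero entries.

An \emph{arithmetic circuit} has gates $+,-,\times,\div$ of fan-in two and may use constants from any extension $\K$ of $\F$. Each gate computes a rational function of the inputs, and division by the zero function is not allowed. The following examples turn circuits into descriptions.

\medskip
\textbf{Example 2.1}: Suppose that a circuit with $g$ gates computes $z\mapsto Mz$. Over the field $\K(z)$, the gradient of each gate is a linear combination of the gradients of its two operands. Take one unknown for each input and each gate, and write these linear combinations as equations. We obtain $g$ equations over $\K(z)$ with at most $3g$ nonzero coefficients. For each value $v$ of the input unknowns they have a unique solution, and in this solution the output unknowns equal $Mv$.

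\textbf{Example 2.2}: Suppose that $M$ is any generator matrix of $\RS_k(x)$. Declare all unknowns of Example 2.1 hidden, and add $n$ equations that equate the outputs with the visible unknowns. This gives $\sigma(\RS_k(x))\le 3g+2n$. The same bound holds for $M=V(x)$, after setting the last $n-k$ input unknowns to zero.

\textbf{Example 2.3}: Suppose that $M=V(x)^{-1}$. Declare the input unknowns visible, and add equations that set the last $n-k$ outputs to zero. This gives $\sigma(\RS_k(x))\le 3g+n$.

\textbf{Example 2.4}: Let $n=2k$, and let $M=(1/(x_{k+i}-x_j))_{i,j\in[k]}$ be a Cauchy matrix. By Lagrange interpolation, $\{(v,Mv)\}$ equals $\RS_k(x)$ up to a scaling of the coordinates. Hence $\sigma(\RS_k(x))\le 3g+n$.

\medskip
Descriptions are more general than circuits, since the equations need not be solvable one at a time. They include all sparse parity-check matrices with auxiliary symbols.

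\subsection{Independent Nodes and the Alignment Condition}\label{sec:align}

We say that $x\in\F^n$ is \emph{$D$-independent} if no nonzero polynomial over $\F_0$ of degree at most $D$ in each variable vanishes at $x$. For $D\ge1$ this implies that the nodes are distinct. Algebraically independent nodes are $D$-independent for every $D$. The complex numbers
\begin{equation}\label{eq:roots}
x_i=\exp(2\pi\sqrt{-1}/p_i),\qquad p_1,\dots,p_n \text{ distinct primes larger than } D+1,
\end{equation}
are also $D$-independent, because $x_i$ has degree $p_i-1>D$ over $\mathbb{Q}(x_1,\dots,x_{i-1})$.

Let $2\le m\le k$, and let $I=I_0\cup I_1\cup I_2$ be a partition with $|I_0|=k-m$ and $|I_1|=|I_2|=m$. Consider a matrix $G$ with $k$ columns and with rows $g_i$, $i\in I$, such that the rows indexed by $I_0\cup I_1$ form a basis. For $i\in I_2$, write $g_i=\sum_{j\in I_0\cup I_1}M_{ij}g_j$. Given a bijection $\pi:I_2\to I_1$, we say that $G$ is \emph{aligned according to $\pi$} if, for all $i\in I_2$,
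\begin{subequations}\label{eq:IA}
\begin{align}
M_{ij}&=0\quad\text{for all } j\ne\pi(i),\label{eq:IAa}\\
M_{i,\pi(i)}&\ne0.\label{eq:IAb}
\end{align}
\end{subequations}
This has the form of the single-beam alignment condition of \cite{SL}. Receiver $i$ hears transmitter $\pi(i)$ and no interference.

\section{Main Results}

For $m\ge2$, define
\[
c(m)=\lceil\log m\rceil,\qquad \beta(m)=\frac{\log (m!)}{\log(c(m)+1)}=(1+o(1))\frac{m\log m}{\log\log m}.
\]
The first result concerns independent nodes. It is proved in Section \ref{sec:proof1}.

\begin{theorem}\label{thm:generic}
Let $2\le k\le n-2$ and $m=\min\{k,n-k\}$. If $x\in\F^n$ is $(k-1)c(m)$-independent, then
\[
\sigma(\RS_k(x))\ge\beta(m).
\]
\end{theorem}

Remark 1: The hypothesis holds for all $k$ when $x$ is $n\lceil\log n\rceil$-independent. In \eqref{eq:roots}, this can be achieved with primes of size $O(n\log n)$.

\medskip
The second result needs no large extension of the prime field. It is proved in Section \ref{sec:proof2}. For a finite set $\Omega\subseteq\F$, \emph{random nodes from $\Omega$} means a uniformly random $n$-tuple of distinct elements of $\Omega$. We write
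\[
q=|\Omega|,\qquad \Lambda=\min\left\{\frac{\log q}{\log n},\ \frac{\log n}{\log\log n}\right\}.
\]

\begin{theorem}\label{thm:random}
Fix $0<\rho\le 1/2$, and let $n$ be sufficiently large in terms of $\rho$. Suppose that $\rho n\le k\le(1-\rho)n$ and $q\ge n^4$. For random nodes $x$ from $\Omega$, with probability at least $1-q^{-\rho n/40}$,
\[
\sigma(\RS_k(x))>\frac{\rho}{40}\,n\Lambda .
\]
\end{theorem}

These two theorems give the circuit lower bounds.

\begin{coro}\label{cor:circuits}
Consider an arithmetic circuit with $g$ gates that computes $V(x)$, $V(x)^{-1}$, a generator matrix of $\RS_{\lfloor n/2\rfloor}(x)$, or (for even $n$) the Cauchy matrix of Example 2.4.
\begin{enumerate}
\item[(a)] If $x$ is $n\lceil\log n\rceil$-independent, then $g\ge(\frac16-o(1))\,n\log n/\log\log n$.
\item[(b)] Let $n$ be large and $q\ge n^4$. For random nodes from $\Omega$, with probability at least $1-q^{-n/120}$, every such circuit has $g\ge(\Lambda/360-1)\,n$.
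\end{enumerate}
\end{coro}

\emph{Proof of Corollary \ref{cor:circuits}}: Let $k=\lfloor n/2\rfloor$. Examples 2.2--2.4 give $\sigma(\RS_k(x))\le3g+2n$. Part (a) follows from Theorem \ref{thm:generic} with $m=k$. Part (b) follows from Theorem \ref{thm:random} with $\rho=1/3$. \QED

\medskip
The bound in (b) is superlinear whenever $q=n^{\omega(1)}$, and it has order $n\log n/\log\log n$ when $q\ge2^{\log^2n}$.

The results leave a gap. Over $\C$, our bound is a factor $O(\log n\log\log n)$ below the algorithm of \cite{BM}, and we do not know whether the denominator $\log\log n$ can be removed. The bound also does not cover every choice of nodes. In particular, it says nothing about the discrete Fourier transform. The nodes \eqref{eq:roots} generate a field of exponential degree, so the problem of an explicit hard matrix with small integer entries is untouched.

The last result concerns rigidity. Let $\mathcal{R}_M(r)$ be the least number of entries of $M$ that must be changed, to values in any extension field, in order to make the rank at most $r$. The proof is given in Appendix \ref{app:rigid}.

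\begin{theorem}\label{thm:rigid}
For all sufficiently large $n$, the inequality
\[
\mathcal{R}_{V(x)}(n/100)>\frac{n\log n}{50}
\]
holds for every $n\lceil\log n\rceil$-independent $x$. If $q\ge2^{\log^2n}$, it also holds with probability at least $1-q^{-n/10}$ for random nodes from $\Omega$.
\end{theorem}

Remark 2: This is weaker than the $n^{1+\delta}$ that Valiant's program requires. For random nodes over arbitrary fields, such a bound would be false by \cite{BGKM}. For generic nodes we leave it open.

\section{Algebraic Tools}

This section contains three tools: an elimination lemma, a lifting of descriptions, and an induction for the hybrid system \eqref{eq:IA}.

\subsection{An Elimination Lemma}

Lemma 4.1 of \cite{SL} concerns a system $\alpha_if_i(\theta)+g_i(\theta)=0$, $f_i(\theta)\ne0$, $i\in[N]$, in unknowns $\theta\in\C^s$. If this system is solvable for a set of parameters $\alpha$ of positive measure, then $N\le s$. The reason is that otherwise $\theta$ can be eliminated, which leaves a nonzero polynomial relation among the parameters. We need a similar statement that compares dimensions of spaces of polynomials, and so keeps track of degrees.

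\begin{lemma}\label{lem:elim}
Let $F_1,\dots,F_N\in\F_0[X_1,\dots,X_n]$ be linearly independent. Let $P_1,\dots,P_N\in\F_0[\theta]$ span a space of dimension less than $N$. Then there is a nonzero $\F_0$-linear combination $Q$ of $F_1,\dots,F_N$ with the following property: $Q(x)=0$ for every $x\in\F^n$ such that the system
\begin{equation}\label{eq:elim}
F_i(x)=\mu P_i(\theta),\qquad i=1,\dots,N,
\end{equation}
has a solution $(\mu,\theta)$ in some extension of $\F$.
\end{lemma}

\emph{Proof of Lemma \ref{lem:elim}}: Choose $\alpha_i\in\F_0$, not all zero, with $\sum_i\alpha_iP_i=0$. Put $Q=\sum_i\alpha_iF_i$. Then $Q\ne0$ by linear independence, and \eqref{eq:elim} gives $Q(x)=\mu\sum_i\alpha_iP_i(\theta)=0$. \QED

\subsection{Lifting a Description}

We lift a code to its vector of maximal minors. The lifted vector depends in a simple way on the description, no matter how many hidden unknowns there are.

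Let $H$ be an $a\times(n+b)$ matrix with $a=n-k+b$. For a $k$-subset $S\subseteq[n]$, let $E_S$ be the $k\times(n+b)$ matrix that selects the coordinates in $S$, and define
\begin{equation}\label{eq:pS}
p_S(H)=\det\begin{pmatrix}E_S\\ H\end{pmatrix}.
\end{equation}
This is an integer polynomial of degree at most one in each entry of $H$.

\begin{lemma}\label{lem:lift}
Let $H$ be a reduced description of $\cC$ over $\K$, and let $G$ be an $n\times k$ generator matrix of $\cC$. Then there is a nonzero $\lambda\in\K$ such that
\[
\det G_S=\lambda\,p_S(H)\qquad\text{for all $k$-subsets } S\subseteq[n].
\]
\end{lemma}

\emph{Proof of Lemma \ref{lem:lift}}: By \eqref{eq:rank}, there is an $(n+b)\times k$ matrix $\tilde G$ whose columns are a basis of $\ker H$ and whose first $n$ rows are $G$. There is also a matrix $R$ with $HR=I_a$. The square matrix $[\tilde G\ R]$ is invertible, since $\tilde Gv+Rw=0$ implies $w=H(\tilde Gv+Rw)=0$ and then $v=0$. Moreover,
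\[
\begin{pmatrix}E_S\\ H\end{pmatrix}[\tilde G\ R]=\begin{pmatrix}G_S&E_SR\\ 0&I_a\end{pmatrix}.
\]
Taking determinants proves the lemma with $\lambda=\det[\tilde G\ R]$. \QED

\subsection{An Induction for the Alignment Condition}

The equations \eqref{eq:IAa} alone do not determine $\pi$, because $M=0$ satisfies them for every $\pi$. The inequalities \eqref{eq:IAb} are therefore essential. With their help, one minor certifies that the system splits into two systems of half the size. All of these smaller systems can then be split at the same time by one further minor.

\begin{lemma}\label{lem:sep}
Let $I=I_0\cup I_1\cup I_2$ be as in Section \ref{sec:align}, and let $c=c(m)$. For each bijection $\pi:I_2\to I_1$ there are $k$-subsets $S_1(\pi),\dots,S_c(\pi)$ of $I$ with the following property. If $G$ is aligned according to $\pi'$, over any field, then
\[
\prod_{\ell=1}^{c}\det G_{S_\ell(\pi)}\ne0\quad\Longleftrightarrow\quad\pi'=\pi .
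\]
\end{lemma}

\emph{Proof of Lemma \ref{lem:sep}}: We first define partitions $\mathcal{T}_0,\dots,\mathcal{T}_c$ of $I_1$, starting from $\mathcal{T}_0=\{I_1\}$. Split each block of $\mathcal{T}_{\ell-1}$ into a first and a second part whose sizes differ by at most one. Let $T_\ell$ be the union of the first parts, and let $\mathcal{T}_\ell$ consist of all nonempty parts. Blocks of $\mathcal{T}_\ell$ have at most $\lceil m/2^\ell\rceil$ elements, so $\mathcal{T}_c$ consists of singletons. Define
\[
S_\ell(\pi)=I_0\cup(I_1\setminus T_\ell)\cup\pi^{-1}(T_\ell).
\]

Let $G$ be aligned according to $\pi'$, and let $\tau=\pi'\circ\pi^{-1}$, a permutation of $I_1$. By \eqref{eq:IAa}, each row of $G_{S_\ell(\pi)}$ is a multiple of one basis row, and by \eqref{eq:IAb} the multiple is nonzero. The basis rows that occur are indexed by $I_0$, $I_1\setminus T_\ell$ and $\tau(T_\ell)$. Therefore
\begin{equation}\label{eq:test}
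\det G_{S_\ell(\pi)}\ne0\quad\Longleftrightarrow\quad\tau(T_\ell)=T_\ell .
\end{equation}
If $\pi'=\pi$, all $c$ minors are nonzero.

Conversely, suppose that all $c$ minors are nonzero. We show by induction on $\ell$ that $\tau$ maps each block of $\mathcal{T}_\ell$ onto itself. This is clear for $\ell=0$. A block of $\mathcal{T}_\ell$ has the form $W\cap T_\ell$ or $W\setminus T_\ell$, with $W\in\mathcal{T}_{\ell-1}$. The permutation $\tau$ preserves $W$ by the induction hypothesis and preserves $T_\ell$ by \eqref{eq:test}, so it preserves the block. For $\ell=c$, this says that $\tau$ is the identity. \QED

\medskip
For $S\subseteq[n]$, let $\Delta_S=\prod_{i<j,\ i,j\in S}(X_j-X_i)$ be the Vandermonde determinant. For $I\subseteq[n]$ partitioned as above, put
\begin{equation}\label{eq:Fpi}
F_\pi=\prod_{\ell=1}^{c(m)}\Delta_{S_\ell(\pi)}\in\F_0[X_i: i\in I].
\end{equation}
Each $F_\pi$ has degree at most $(k-1)c(m)$ in each variable.

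\begin{coro}\label{cor:indep}
The $m!$ polynomials $F_\pi$ are linearly independent over $\F_0$.
\end{coro}

\emph{Proof of Corollary \ref{cor:indep}}: Suppose that $\sum_\pi\alpha_\pi F_\pi=0$, and fix $\pi'$. Substitute $X_{\pi'(i)}$ for $X_i$, for all $i\in I_2$. The matrix $(X_i^{j-1})_{i\in I,\,j\in[k]}$ then becomes aligned according to $\pi'$, over the field of rational functions in the remaining variables. By Lemma \ref{lem:sep}, the substitution sends $F_\pi$ to zero exactly when $\pi\ne\pi'$. Hence $\alpha_{\pi'}=0$. \QED

\subsection{Application to Permutation Networks}

We illustrate the tools on a problem in which \eqref{eq:IA} appears directly. Consider a directed acyclic graph with $m\ge2$ sources, $m$ sinks and $s$ edges. Once a gain in $\F$ is assigned to each edge, every vertex other than a source carries the weighted sum of the signals at its in-neighbors. This defines a transfer matrix $M$ from the sources to the sinks.

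\begin{proposition}\label{prop:perm}
Suppose that for every bijection $\pi$ from the sinks to the sources, there are gains $\theta_\pi\in\F^s$ for which $M$ satisfies \eqref{eq:IA}. Then $s\ge\beta(m)$.
\end{proposition}

\emph{Proof of Proposition \ref{prop:perm}}: Write one equation for each non-source vertex, and declare the sources and sinks visible. This gives a description $H(\theta)$ of $\{(v,Mv)\}$. It is reduced, because the columns of the non-source vertices form a triangular matrix with nonzero diagonal. Each gain occurs in one entry of $H(\theta)$. Thus $P_\pi(\theta)=\prod_\ell p_{S_\ell(\pi)}(H(\theta))$ has degree at most $c(m)$ in each gain.

Apply Lemmas \ref{lem:lift} and \ref{lem:sep} to the generator matrix $\binom{I_m}{M}$, with $k=m$. They show that $P_\pi(\theta_{\pi'})\ne0$ if and only if $\pi=\pi'$. The $P_\pi$ are therefore linearly independent, and $m!\le(c(m)+1)^s$. \QED

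\medskip
Routing alone needs $\Theta(m\log m)$ edges \cite{Sha,Ben}. So scalar linear coding, over any field, saves at most a factor $O(\log\log m)$. Counting the choices of gains gives only $s\ge\log(m!)/\log|\F|$, which is useless for large fields. Our argument needs $2^{\omega(m)}$ permutations to give a superlinear bound. It therefore does not apply to the problem on cyclic shifts discussed in \cite{GRW}.

\section{Proof of Theorem \ref{thm:generic}}\label{sec:proof1}

\subsection{Preliminary Analysis}

The entries of a description play the role of the design variables in \cite{SL}, and the nodes play the role of the generic channel coefficients. Comparing their numbers gives a bound of at most $n$. To do better, we must use the high degree of the code as a function of the nodes.

Shoup and Smolensky do this with products of about $n$ entries of $V(x)$, which span a space of dimension $n^{\Omega(n)}$. In a deep circuit, however, one constant can lie on a path for each of these entries. The product can then have degree about $n$ in that constant. Polynomials of this degree in $s$ constants span a space of dimension $n^{\Theta(s)}$, and the comparison again gives only $s=\Omega(n)$.

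A minor combines many entries and still has degree at most one in each constant. Single minors are not enough, since a code has at most $2^n$ maximal minors. By Corollary \ref{cor:indep}, products of only $c(m)$ of them already span a space of dimension at least $m!$.

\subsection{Elimination for a Fixed Pattern}

We prove a statement about every subset of the nodes, since it will be needed again in Section \ref{sec:proof2}.

\begin{proposition}\label{prop:ann}
Let $2\le m\le\min\{k,n-k\}$. Let $\cP$ be a pattern with $s<\beta(m)$ nonzero positions, and let $I\subseteq[n]$ have $k+m$ elements. Then there is a nonzero polynomial $Q_{\cP,I}\in\F_0[X_i:i\in I]$, of degree at most $(k-1)c(m)$ in each variable, with the following property. If $x\in\F^n$ has distinct entries and $\RS_k(x)$ has a reduced description with pattern $\cP$, then $Q_{\cP,I}(x)=0$.
\end{proposition}

\emph{Proof of Proposition \ref{prop:ann}}: Write $c=c(m)$, and partition $I$ as in Section \ref{sec:align}. Let $H(\theta)$ be the matrix with indeterminates $\theta_1,\dots,\theta_s$ in the positions of $\cP$ and zeros elsewhere. For each bijection $\pi:I_2\to I_1$, define
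\[
P_\pi(\theta)=\prod_{\ell=1}^{c}p_{S_\ell(\pi)}(H(\theta))\in\F_0[\theta].
\]
By \eqref{eq:pS}, each $P_\pi$ has degree at most $c$ in each variable. So these polynomials span a space of dimension at most $(c+1)^s$, which is less than $m!$ because $s<\beta(m)$. By Corollary \ref{cor:indep}, Lemma \ref{lem:elim} applies to the families $(F_\pi)$ and $(P_\pi)$. Let $Q_{\cP,I}$ be the polynomial it provides. It is a linear combination of the $F_\pi$, so it has the stated variables and degrees.

Now suppose that $H(\theta^*)$ is a reduced description of $\RS_k(x)$ over $\K$. Apply Lemma \ref{lem:lift} to the first $k$ columns of $V(x)$. It gives $\Delta_S(x)=\lambda\,p_S(H(\theta^*))$ for all $S$, with one and the same $\lambda$. Multiplying $c$ of these identities, we get
\[
F_\pi(x)=\lambda^cP_\pi(\theta^*)\qquad\text{for all }\pi .
\]
Thus \eqref{eq:elim} is solvable, and $Q_{\cP,I}(x)=0$. \QED

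\medskip
\emph{Proof of Theorem \ref{thm:generic}}: Suppose that $\sigma(\RS_k(x))<\beta(m)$. Then $\RS_k(x)$ has a reduced description of size less than $\beta(m)$. Apply Proposition \ref{prop:ann} to its pattern, with $I=[k+m]$. We obtain a nonzero polynomial over $\F_0$ that vanishes at $x$ and has degree at most $(k-1)c(m)$ in each variable. This contradicts the hypothesis on $x$. \QED

\section{Proof of Theorem \ref{thm:random}}\label{sec:proof2}

\subsection{Preliminary Analysis}

Nodes in a small field satisfy many polynomial relations, so we must take a union bound over the $n^{O(s)}$ patterns. One relation per pattern would bound its probability only by about $n^{O(1)}/q$, which is far too weak. We use instead that the count fails on \emph{every} subsystem of $k+m$ nodes. Fewer than $k+m$ nodes can then vary freely, and each of the others costs a factor close to $q$. The next lemma makes this precise by the standard method of footprints \cite{GH}.

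\begin{lemma}\label{lem:foot}
Let $Z\subseteq\Omega^n$, $D\ge1$ and $1\le h\le n$. Suppose that for every $h$-subset $I\subseteq[n]$, some nonzero polynomial $Q_I\in\F[X_i:i\in I]$ of degree at most $D$ in each variable vanishes on $Z$. Then, with $t=n-h+1$,
\[
|Z|\le2^nD^tq^{n-t}.
\]
\end{lemma}

\emph{Proof of Lemma \ref{lem:foot}}: Fix a monomial order. Call a monomial \emph{standard} if it is not the leading monomial of any polynomial that vanishes on $Z$. The standard monomials form a basis of the space of functions $Z\to\F$ \cite[Chapter 5, \S3]{CLO}, so there are exactly $|Z|$ of them.

The polynomial $\prod_{\omega\in\Omega}(X_i-\omega)$ vanishes on $Z$, so every exponent of a standard monomial is less than $q$. The leading monomial of $Q_I$ divides $\prod_{i\in I}X_i^D$, so a standard monomial has at most $h-1$ exponents that are at least $D$. Hence at least $t$ of its exponents are less than $D$. There are at most $\binom ntD^tq^{n-t}$ such monomials. \QED

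\subsection{Summing over the Patterns}

Put
\[
m=\min\{k,\lfloor(n-k)/2\rfloor\},\qquad s=\lfloor\rho n\Lambda/40\rfloor .
\]
For large $n$ we have $m\ge\rho n/3$ and $1\le s\le n^2$. Since $\Lambda\le\log n/\log\log n$, we also have $s<\beta(m)$.

We first count the patterns of size at most $s$. Such a pattern has $a,b\le s$. It is determined by $b$ and by at most $s$ positions in an array with at most $s(n+s)$ cells. The number of patterns is therefore at most
\begin{equation}\label{eq:patterns}
(s+1)\big(s(n+s)+1\big)^s\le n^{6s}\le q^{6\rho n/40},
\end{equation}
where the last step uses $\Lambda\le\log q/\log n$.

Next, fix one such pattern $\cP$. Let $Z_\cP$ be the set of tuples $x\in\Omega^n$ with distinct entries for which $\RS_k(x)$ has a reduced description with pattern $\cP$. By Proposition \ref{prop:ann}, Lemma \ref{lem:foot} applies to $Z_\cP$ with $h=k+m$ and $D=n^2\le q^{1/2}$. Here $t=n-k-m+1\ge(n-k)/2\ge\rho n/2$, so
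\begin{equation}\label{eq:one}
|Z_\cP|/q^n\le2^nq^{-t/2}\le2^nq^{-10\rho n/40}.
\end{equation}

Finally, since $q\ge n^4$, at least half of the tuples in $\Omega^n$ have distinct entries. Combining \eqref{eq:patterns} and \eqref{eq:one}, we obtain for large $n$
\[
\Pr\big[\sigma(\RS_k(x))\le s\big]\le2^{n+1}q^{-4\rho n/40}\le q^{-\rho n/40}.
\]
Outside this event, $\sigma(\RS_k(x))\ge s+1>\rho n\Lambda/40$. \QED

\appendix
\bigskip
\noindent{\Large\bf Appendix}

\section{Proof of Theorem \ref{thm:rigid}}\label{app:rigid}

The proof follows those of Theorems \ref{thm:generic} and \ref{thm:random}. The additional observation is that a matrix of low rank has many parameters but few nonzero minors. Put
\[
k=m=\lfloor n/3\rfloor,\qquad c=c(m)\le\log n,\qquad r=\lfloor n/100\rfloor,\qquad s=\lfloor n\log n/50\rfloor .
\]
Fix a set $\mathcal{E}$ of exactly $s$ positions in an $n\times n$ matrix, and a set $I\subseteq[n]$ of $2k$ rows. Partition $I$ as in Section \ref{sec:align}, with $I_0=\emptyset$.

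Suppose that $V(x)=L+Y$, where $\mathrm{rank}(L)\le r$ and $Y$ vanishes outside $\mathcal{E}$. For a $k$-subset $S\subseteq I$, the expansion of the determinant of a sum gives
\begin{equation}\label{eq:sum}
\Delta_S(x)=\sum_{R\subseteq S,\ T\subseteq[k],\ |R|=|T|\le r}\pm\det L[R,T]\,\det Y[S\setminus R,[k]\setminus T].
\end{equation}
The signs depend only on $S$, $R$ and $T$. Terms with $|R|>r$ have been dropped because they vanish.

Replace the entries of $Y$ in $\mathcal{E}$ by indeterminates $\theta_1,\dots,\theta_s$. Replace each $\det L[R,T]$, including the empty minor, by an indeterminate $\eta_{R,T}$. The number of the latter is
\[
N\le\Big(\sum_{j\le r}\binom nj\Big)^2\le2^{2h_2(1/100)n}\le2^{0.162n},
\]
where $h_2$ is the binary entropy function. The right side of \eqref{eq:sum} becomes a polynomial $\tilde p_S(\eta,\theta)$. It is a linear form in $\eta$ and has total degree at most $k$ in $\theta$. The products $P_\pi=\prod_{\ell=1}^c\tilde p_{S_\ell(\pi)}$ therefore span a space of dimension at most $N^c\binom{s+ck}{s}$.

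For large $n$ we have $ck\le17s$, so $\binom{s+ck}{s}\le(18e)^s\le2^{0.113\,n\log n}$. Hence the dimension is at most $2^{0.275\,n\log n}$. This is less than $m!=2^{(1/3-o(1))n\log n}$.

By Corollary \ref{cor:indep} and Lemma \ref{lem:elim}, there is a nonzero polynomial $Q_{\mathcal{E},I}\in\F_0[X_i:i\in I]$ that vanishes at every $x$ for which $V(x)$ has such a decomposition. It has degree at most $(k-1)c$ in each variable. If $\mathcal{R}_{V(x)}(n/100)\le s$, then a decomposition exists for some $\mathcal{E}$, so $x$ is not $n\lceil\log n\rceil$-independent. This proves the first assertion.

For the second assertion, the number of sets $\mathcal{E}$ is at most $n^{2s}\le2^{n\log^2n/25}\le q^{n/25}$. For each $\mathcal{E}$, apply Lemma \ref{lem:foot} with $h=2k$ and $D=n^2\le q^{1/2}$, so that $t\ge n/3$. The tuples that admit a decomposition with this $\mathcal{E}$ form a fraction at most $2^nq^{-n/6}$ of $\Omega^n$. At least half of all tuples have distinct entries. For large $n$, the failure probability is therefore at most $2^{n+1}q^{n/25-n/6}\le q^{-n/10}$. \QED

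{\footnotesize
\begin{thebibliography}{99}

\bibitem{BM} A. Borodin and R. Moenck, ``Fast modular transforms,'' \emph{Journal of Computer and System Sciences}, vol. 8, pp. 366--386, 1974.

\bibitem{Str73} V. Strassen, ``Die Berechnungskomplexit\"at von elementarsymmetrischen Funktionen und von Interpolationskoeffizienten,'' \emph{Numerische Mathematik}, vol. 20, pp. 238--251, 1973.

\bibitem{Mor} J. Morgenstern, ``Note on a lower bound of the linear complexity of the fast Fourier transform,'' \emph{Journal of the ACM}, vol. 20, pp. 305--306, 1973.

\bibitem{SS} V. Shoup and R. Smolensky, ``Lower bounds for polynomial evaluation and interpolation problems,'' \emph{Computational Complexity}, vol. 6, pp. 301--311, 1997. Preliminary version in FOCS 1991.

\bibitem{LokSurvey} S. V. Lokam, ``Complexity lower bounds using linear algebra,'' \emph{Foundations and Trends in Theoretical Computer Science}, vol. 4, pp. 1--155, 2009.

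\bibitem{KV} M. Kumar and B. L. Volk, ``Lower bounds for matrix factorization,'' in \emph{Computational Complexity Conference (CCC)}, 2020.

\bibitem{Val} L. G. Valiant, ``Graph-theoretic arguments in low-level complexity,'' in \emph{Mathematical Foundations of Computer Science}, 1977, pp. 162--176.

\bibitem{Lok} S. V. Lokam, ``On the rigidity of Vandermonde matrices,'' \emph{Theoretical Computer Science}, vol. 237, pp. 477--483, 2000.

\bibitem{SSS} M. A. Shokrollahi, D. A. Spielman, and V. Stemann, ``A remark on matrix rigidity,'' \emph{Information Processing Letters}, vol. 64, pp. 283--285, 1997.

\bibitem{DL} Z. Dvir and A. Liu, ``Fourier and circulant matrices are not rigid,'' \emph{Theory of Computing}, vol. 16, no. 20, 2020.

\bibitem{BGKM} V. Bhargava, S. Ghosh, M. Kumar, and C. K. Mohapatra, ``Fast, algebraic multivariate multipoint evaluation in small characteristic and applications,'' in \emph{ACM Symposium on Theory of Computing (STOC)}, 2022.

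\bibitem{SL} R. Sun and Z.-Q. Luo, ``Interference alignment using finite and dependent channel extensions: the single beam case,'' \emph{IEEE Transactions on Information Theory}, vol. 61, no. 1, 2015. Preprint, 2013.

\bibitem{RLL} M. Razaviyayn, G. Lyubeznik, and Z.-Q. Luo, ``On the degrees of freedom achievable through interference alignment in a MIMO interference channel,'' \emph{IEEE Transactions on Signal Processing}, vol. 60, no. 2, pp. 812--821, 2012.

\bibitem{Str74} V. Strassen, ``Polynomials with rational coefficients which are hard to compute,'' \emph{SIAM Journal on Computing}, vol. 3, pp. 128--149, 1974.

\bibitem{RBG} L. R\'onyai, L. Babai, and M. K. Ganapathy, ``On the number of zero-patterns of a sequence of polynomials,'' \emph{Journal of the American Mathematical Society}, vol. 14, pp. 717--735, 2001.

\bibitem{Lin} B. Lindstr\"om, ``On the vector representations of induced matroids,'' \emph{Bulletin of the London Mathematical Society}, vol. 5, pp. 85--90, 1973.

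\bibitem{Ho} T. Ho, M. M\'edard, R. Koetter, D. R. Karger, M. Effros, J. Shi, and B. Leong, ``A random linear network coding approach to multicast,'' \emph{IEEE Transactions on Information Theory}, vol. 52, no. 10, pp. 4413--4430, 2006.

\bibitem{Sha} C. E. Shannon, ``Memory requirements in a telephone exchange,'' \emph{Bell System Technical Journal}, vol. 29, pp. 343--349, 1950.

\bibitem{Ben} V. E. Bene\v{s}, ``Optimal rearrangeable multistage connecting networks,'' \emph{Bell System Technical Journal}, vol. 43, pp. 1641--1656, 1964.

\bibitem{GRW} A. Golovnev, O. Regev, and O. Weinstein, ``The minrank of random graphs,'' arXiv:1607.04842, 2016.

\bibitem{GH} O. Geil and T. H{\o}holdt, ``Footprints or generalized Bezout's theorem,'' \emph{IEEE Transactions on Information Theory}, vol. 46, no. 2, pp. 635--641, 2000.

\bibitem{CLO} D. Cox, J. Little, and D. O'Shea, \emph{Ideals, Varieties, and Algorithms}, 4th ed., Springer, 2015.

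\end{thebibliography}
}

\end{document}
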